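\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{conjecture}[subsection]{Conjecture}
\newtheorem{problem}[subsection]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\def\F{\mathbb{F}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\eps{\varepsilon}

\begin{document}

\title[Randomised protocols for XOR functions]{A note on randomised protocols for XOR functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that four players hold $x_1,x_2,x_3,x_4 \in \F_2^n$ and can evaluate $f(x_1+x_2+x_3+x_4)$ by a randomised protocol using $c$ bits. We show that $f$ has a randomised parity decision tree of depth $c^{O(1)}$. The bound does not depend on $n$, the number of rounds is unrestricted, and $f$ may be partial. We also disprove the linear sketching conjecture of Kannan, Mossel, Sanyal and Yaroslavtsev: there is a total function with a two-player one-way protocol of cost $O(\log n)$ whose randomised linear sketches all have dimension at least $n^{1/3}$.
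\end{abstract}

\maketitle

\section{Introduction}

Let $G = \F_2^n$, and let $f$ be a $\{0,1\}$-valued function defined on all or part of $G$. A \emph{parity decision tree} examines an unknown $z \in G$ by asking for values $\xi \cdot z$, choosing each $\xi$ in the light of the earlier answers. We write $D^\oplus(f)$ for the least depth of such a tree computing $f$. We write $R^\oplus(f)$ for the corresponding quantity when the tree is random and may err with probability $1/3$ on each input.

Suppose instead that $k$ players hold $x_1,\dots,x_k \in G$, each seeing only their own vector, and that they write bits on a common blackboard in order to determine $f(x_1+\dots+x_k)$. Let $D_k(f)$ be the number of bits needed deterministically, and let $R_k(f)$ be the number needed with public randomness and error $1/3$. The players can answer a parity query using $k$ bits, so $R_k(f) \leq kR^\oplus(f)$, and similarly for $D_k$. For deterministic protocols there is a converse, due to Hatami, Hosseini and Lovett \cite{hhl}.\footnote{We write $X \ll Y$ or $X = O(Y)$ if $X \leq CY$ for an absolute constant $C$.}

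\begin{theorem}[Deterministic lifting]
If $f$ is total then $D^\oplus(f) \ll D_2(f)^6$.
\end{theorem}

A polynomial bound in terms of $D_4(f)$ had been obtained earlier by Yao \cite{yao}. Both proofs rest on the structure of sumsets in $\F_2^n$. The randomised analogue, raised in \cite{hhl} for two players, has been much more resistant.

\begin{problem}[Randomised lifting]\label{lift}
Fix $k \geq 2$. Is $R^\oplus(f)$ bounded by a polynomial in $R_k(f)$?
\end{problem}

Sampling Fourier coefficients gives $R^\oplus(f) \leq 2^{O(R_2(f))}$, and to our knowledge no polynomial bound was known for any fixed $k$. Hosseini, Lovett and Yaroslavtsev \cite{hly} obtained a linear bound when there are of order $n$ players, each speaking once. G\"o\"os, Pitassi and Watson \cite{gpw} proved a randomised lifting theorem in which addition modulo $2$ is replaced by a gadget whose size grows with $n$. Our first result answers Problem \ref{lift} for every $k \geq 4$, by simulating the whole transcript.

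\begin{theorem}[First Main Theorem]\label{main1}
Let $\Pi$ be a deterministic four-player protocol on $G^4$ using at most $c \geq 1$ bits, and let $0 < \eps \leq 1/2$. There is a randomised parity decision tree of depth $(c/\eps)^{O(1)}$ with the following property. For every $z \in G$, its output is within total variation distance $\eps$ of the transcript of $\Pi$ on a uniformly random solution of $x_1+x_2+x_3+x_4 = z$.
\end{theorem}

To apply this to a randomised protocol, sample the public coins, take $\eps = 1/12$, and take a majority vote over a bounded number of runs. Since $R_k(f)$ is non-decreasing in $k$, we obtain the following.

\begin{corollary}\label{cor}
For every partial or total $f$ and every $k \geq 4$,
\[ R_k(f)/k \leq R^\oplus(f) \ll R_k(f)^{O(1)}. \]
\end{corollary}

\begin{remark}
Our argument needs two disjoint pairs of players, and it leaves the cases $k=2,3$ of Problem \ref{lift} open. We have not tried to optimise the exponent.
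\end{remark}

There is also a non-adaptive form of the problem. A \emph{linear sketch} is a parity decision tree whose queries are all chosen in advance. Let $R^{\mathrm{lin}}(f)$ be the least number of queries in a randomised linear sketch for $f$ with error $1/3$. Let $R^{\to}(f)$ be the cost of the best two-player randomised protocol in which the first player sends one message and the second gives the answer. Then $R^\to(f) \leq R^{\mathrm{lin}}(f)$, and Kannan, Mossel, Sanyal and Yaroslavtsev \cite{kmsy} proposed that this is essentially sharp.

\begin{conjecture}[Linear sketching conjecture]\label{sketch}
For total $f$, the quantities $R^\to(f)$ and $R^{\mathrm{lin}}(f)$ agree up to factors polylogarithmic in $n$.
\end{conjecture}

The corresponding deterministic quantities are equal \cite{mo}. Our second result is that the conjecture is false.

\begin{theorem}[Second Main Theorem]\label{main2}
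For infinitely many $n$ there is a total function $f : \F_2^n \to \{0,1\}$ with $R^\to(f) \ll \log n$ and $R^{\mathrm{lin}}(f) \geq n^{1/3}$.
\end{theorem}

The proof of Theorem \ref{main1} includes an increment step in the spirit of that used by Green and Tao \cite{gt} for the Balog--Szemer\'edi--Gowers and Freiman theorems. They consider four sets, which may lie in different cosets, and cut them into smaller cosets by an increment argument until they are flat. For flat sets, the solutions of $a_1+a_2+a_3+a_4=0$ can be analysed directly. For us the four sets describe what is known about the players' inputs, and each cut is paid for with parity queries.

In \S\ref{flat-sec} we treat the flat case, using the spread sets and the sifting argument of Kelley and Meka \cite{km}. If one pair of sets is flat, then the inputs of the other two players are essentially independent of $z$, so their messages can be simulated without queries. In \S\ref{sim-sec} we use an entropy increment to make that other pair flat in its turn, and the two pairs then exchange roles. This exchange is the main new point. It allows flatness to be restored any number of times with no loss in the parameters. Simulating a protocol on a random preimage of $z$, while repeatedly restoring pseudorandomness, is the strategy of \cite{gpw}.

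Theorem \ref{main2} is proved in \S\ref{sketch-sec}, and needs no increment argument. It adapts the idea by which Lubetzky and Stav \cite{ls} showed that non-linear index codes can beat linear ones, namely to use the matrices of Frankl and Wilson \cite{fw} in two different characteristics.

\section{The flat case}\label{flat-sec}

Let $V \leq G$ be a subspace. When we work \emph{over $V$}, each set or function lives on a coset of $V$, and densities, inner products and $L^p$ norms refer to the uniform probability measure on that coset. For $g$ on $a+V$ and $h$ on $b+V$, we define $g*h(x) := \E_{y \in a+V}\, g(y)h(x+y)$ for $x \in a+b+V$. If $A$ has density $\alpha > 0$ then $\mu_A := \alpha^{-1}1_A$. In particular, if $W \leq V$ then $g * \mu_W$ is obtained by averaging $g$ over cosets of $W$.

We quote one result, which is Theorem 2 of Hosseini, Kelley and Lovett \cite{hkl}. A similar estimate was found independently by Fei \cite{fei}.

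\begin{theorem}[Almost-periodicity]\label{ap}
Let $A \subseteq V$ have density $\alpha > 0$, and let $0 < \eps \leq 1/4$. There is a subspace $W \leq V$ of codimension $O(\eps^{-4}\log^3(2/\alpha))$ such that $\|\mu_A*\mu_A(\cdot+w) - \mu_A*\mu_A\|_1 < \eps$ for all $w \in W$.
\end{theorem}

\begin{definition}[Spread sets]
A subset of density $\alpha>0$ in a coset of $V$ is \emph{$(\eta,R)$-spread} if it has density at most $(1+\eta)\alpha$ on every coset of every subspace of codimension at most $R$ in $V$.
\end{definition}

The next three lemmas are variants of arguments in \cite{km}, and we prove them in the form that we need. In all three, $0 < \eta \leq 1/100$, $d \geq 1$, and $p$ is a positive integer.

\begin{lemma}[Partition into spread sets]\label{partition}
Let $A \subseteq V$, $R \geq 1$ and $0 < \theta < 1$. Apart from a remainder of density less than $\theta$, the set $A$ can be partitioned into pieces of the following kind. Each piece is an $(\eta,R)$-spread subset, of density at least $\theta$, of a coset of a subspace of codimension at most $R\lceil 2\eta^{-1}\log(1/\theta)\rceil$.
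\end{lemma}

\begin{proof}
Suppose that the part of $A$ not yet used has density at least $\theta$. As long as it is not spread, restrict it to a coset of relative codimension at most $R$ on which its density increases by a factor greater than $1+\eta$. This can happen at most $2\eta^{-1}\log(1/\theta)$ times. Remove the resulting piece, and repeat.
\end{proof}

\begin{lemma}[Sifting]\label{sift}
There is $R_0 = (dp/\eta)^{O(1)}$ with the following property. Suppose that $\tau \geq 2^{-d}$, and that $A \subseteq V$ has density at most $\tau$ on every coset of codimension at most $R_0$. Then $\|1_A*1_A\|_p \leq (1+4\eta)\tau^2$.
\end{lemma}

\begin{proof}
By monotonicity of norms we may assume that $p \geq 10\eta^{-2}$, so that $(\frac{1+2\eta}{1+4\eta})^p \leq \eta/8$. Put $\psi := 1_A*1_A$ and $M := \|\psi\|_p^p$, and suppose that $M > ((1+4\eta)\tau^2)^p$. Let $S := \{x : \psi(x) \geq (1+2\eta)\tau^2\}$.

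For a uniformly random $s \in V^p$, let $A(s) := \bigcap_{i=1}^p (A+s_i)$, with density $\alpha(s)$. Then $\E_s\, 1_{A(s)}*1_{A(s)} = \psi^p$, and therefore
\[ \E_s\, \alpha(s)^2 = M, \qquad \E_s \langle 1_{A(s)}*1_{A(s)}, 1_{V \setminus S}\rangle \leq \eta M/8. \]
Those $s$ with $\alpha(s) \leq \tau^p/2$ contribute at most $M/4$ to the first expectation. Hence there is $s$ with $\alpha(s) > \tau^p/2$ for which $\phi := \mu_{A(s)}*\mu_{A(s)}$ satisfies $\langle \phi,1_S\rangle \geq 1-\eta/6$.

Theorem \ref{ap} gives a subspace $W$ of codimension $O(\eta^{-4}(dp)^3)$ with $\|\phi*\mu_W - \phi\|_1 \leq \eta/8$. It follows that
\[ \langle \phi, \psi*\mu_W\rangle = \langle \phi*\mu_W,\psi\rangle \geq (1-\eta/3)(1+2\eta)\tau^2 > \tau^2. \]
If $R_0$ is at least the codimension of $W$, then $\psi*\mu_W = 1_A*(1_A*\mu_W) \leq \tau^2$ everywhere. This is a contradiction.
\end{proof}

\begin{lemma}[One spread set suffices]\label{absorb}
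There is $R = (dp/\eta)^{O(1)}$ with the following property. If $A,B \subseteq V$ have density at least $2^{-d}$ and $A$ is $(\eta,R)$-spread, then $\|\mu_A*\mu_B\|_p \leq 1+8\eta$.
\end{lemma}

\begin{proof}
For non-negative $g,h$ we have
\[ \|g*h\|_p^p = \sum_{\xi_1+\dots+\xi_p=0}\ \prod_{i=1}^p \hat g(\xi_i)\hat h(\xi_i). \]
The Fourier coefficients are real, so the Cauchy--Schwarz inequality gives
\begin{equation}\label{decouple}
\|g*h\|_p^2 \leq \|g*g\|_p\,\|h*h\|_p.
\end{equation}

Let $\alpha,\beta$ be the densities of $A,B$, and put $\theta := \eta 2^{-2d}$. Take $R_0$ from Lemma \ref{sift} with $d$ replaced by $\log_2(1/\theta)$. Use Lemma \ref{partition} to split $B$ into $(\eta,R_0)$-spread pieces $B_j$ and a remainder of density less than $\theta$. Say that $B_j$ has density $\beta_j$ in a coset of $V_j$. Take $R := R_0 + R_0\lceil 2\eta^{-1}\log(1/\theta)\rceil$.

Let $A'$ be the intersection of $A$ with any coset of $V_j$. Over $V_j$, Lemma \ref{sift} applies to $A'$ with $\tau = (1+\eta)\alpha$, and to $B_j$ with $\tau = (1+\eta)\beta_j$. By \eqref{decouple}, the convolution $1_{A'}*1_{B_j}$ over $V_j$ has $L^p$ norm at most $(1+4\eta)(1+\eta)^2\alpha\beta_j \leq (1+7\eta)\alpha\beta_j$. This holds for every coset, so over $V$ we have
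\[ \|1_A*1_{B_j}\|_p \leq (1+7\eta)\alpha|B_j|/|V|. \]
Now sum over $j$. The remainder contributes at most $\theta \leq \eta\alpha\beta$.
\end{proof}

From now until the end of \S\ref{sim-sec} we fix parameters
\[ 0 < \delta \leq 1/100, \qquad d \geq \log_2(2/\delta), \qquad p := \lceil 4d/\delta\rceil. \]

\begin{definition}[Flat pairs]
Two non-empty subsets $A,B$ of cosets of $V$ form a \emph{flat pair over $V$} if $\|\mu_A*\mu_B\|_p \leq 1+\delta$.
\end{definition}

No lower bound on the densities of $A$ and $B$ is required here.

\begin{proposition}[Counting solutions, flat case]\label{count}
Let $A,B,C,D$ be non-empty subsets of four cosets of $V$ whose sum contains $z$. Suppose that $(A,B)$ is flat over $V$ and that $C$ has density at least $2^{-d}$. Write $g := \mu_A*\mu_B$.
\begin{enumerate}
\item If $E \subseteq C \times D$ has size $\rho|C||D|$, then the number of elements of $A \times B \times E$ whose four coordinates sum to $z$ is at most
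\[ \big((1+2\delta)\rho+\delta\big)\,|A||B||C||D|/|V|. \]
\item If $V' \leq V$, then the proportion of $(x,y) \in C \times D$ for which $g*\mu_{V'}(z+x+y) > 1+2\delta$ is at most $\delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $h \geq 0$ and $\|h\|_p \leq 1+\delta$, then
\[ \E\, h1_{h>1+2\delta} \leq \frac{(1+\delta)^p}{(1+2\delta)^{p-1}} \leq 2e^{-\delta p/2} \leq \delta 2^{-d}. \]
Let $(x,y)$ be uniform on $C \times D$. Then $w := z+x+y$ takes each value with probability at most $2^d/|V|$, and so
\begin{equation}\label{tail}
\E\, h(w)1_{h(w)>1+2\delta} \leq \delta.
\end{equation}
The number of solutions in (1) equals $|A||B||C||D||V|^{-1}\,\E\, 1_E(x,y)g(w)$, so (1) follows from \eqref{tail} with $h=g$. For (2), take $h = g*\mu_{V'}$.
\end{proof}

\section{Proof of Theorem \ref{main1}}\label{sim-sec}

We first show that almost all of a dense rectangle $C \times D$ can be covered by flat pairs. It is essential that they are all flat over the same subspace $V'$, since Proposition \ref{count}(2) applies only to a subspace that does not depend on $(x,y)$.

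\begin{proposition}[Covering by flat pairs]\label{refresh}
There is $r = (d/\delta)^{O(1)}$ with the following property. Let $C,D$ be subsets of cosets of $V$, each of density at least $2^{-d}$, and let $V_0 \leq V$ have codimension at most $r$. Then we can find
\begin{itemize}
\item a subspace $V' \leq V_0$, of codimension $(d/\delta)^{O(1)}$ in $V$;
\item disjoint sets $C' \subseteq C$, called \emph{pieces}, each contained in a coset $F(C')$ of a subspace $V(C') \leq V'$ of codimension at most $r$ in $V'$;
\item for each piece $C'$ and each coset $Y$ of $V'$, at most one set $D' \subseteq D \cap Y$, called a \emph{partner} of $C'$;
\end{itemize}
such that the following hold.
\begin{enumerate}
\item Each piece forms a flat pair over $V'$ with each of its partners.
\item The resulting rectangles $C' \times D'$ cover at least $(1-\delta)|C||D|$ points.
\item We have $\sum_{C'}|F(C')| \leq 100|V|/\delta$.
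\end{enumerate}
\end{proposition}

\begin{proof}
Put $\eta := \delta/100$ and $d_1 := d+2\log_2(1/\eta)$. Take $R$ from Lemma \ref{absorb} with parameters $\eta,d_1,p$, and let $r := R\lceil 2d_1/\eta\rceil$.

\emph{The subspace.} Let $y$ be uniform on $D$, and write $\mathbf{H}$ for Shannon entropy, with natural logarithms. For $W \leq V$ define
\[ \Phi(W) := \log|V/W| - \mathbf{H}(y+W), \]
so that $0 \leq \Phi(W) \leq d$. Start from $V_0$. Whenever the current subspace has a subspace of relative codimension at most $r$ on which $\Phi$ is larger by more than $\eta^6$, pass to it. After at most $d\eta^{-6}$ steps we reach a subspace $V'$, of codimension at most $r(1+d\eta^{-6})$ in $V$, such that
\begin{equation}\label{stable}
\Phi(W) \leq \Phi(V')+\eta^6
\end{equation}
for every $W \leq V'$ of codimension at most $r$ in $V'$.

\emph{The pieces.} Discard the cosets of $V'$ on which $C$ has density less than $\eta2^{-d}$. In any other coset, say with density $\gamma$, apply Lemma \ref{partition} with $\theta = \eta\gamma \geq 2^{-d_1}$. This produces $(\eta,R)$-spread pieces $C'$ in cosets $F(C')$ of codimension at most $r$ in $V'$. Altogether we lose a proportion at most $2\eta$ of $C$.

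Each piece has density at least $\eta\gamma$ in $F(C')$. The cosets $F(C')$ arising from a single coset of $V'$ therefore have total size at most $|V'|/\eta$, which proves (3).

\emph{The partners.} Fix a piece $C'$ and put $W := V(C')$. Let $Y$ be a coset of $V'$ on which $D$ has density $\beta(Y)>0$. For each coset $Z \subseteq Y$ of $W$, write the density of $D$ on $Z$ as $h(Z)\beta(Y)$. If $Y$ is distributed as $y+V'$ and $Z$ is uniform among the cosets of $W$ in $Y$, then the chain rule gives
\[ \Phi(W)-\Phi(V') = \E_Y\E_Z\, h(Z)\log h(Z). \]
By \eqref{stable} and Pinsker's inequality, $\E_Y\E_Z|h(Z)-1| \leq 2\eta^3$.

Call $Z$ \emph{typical} if $|h(Z)-1| \leq \eta$. The proportion of $D \cap Y$ lying in atypical cosets is at most $(1+\eta^{-1})\E_Z|h(Z)-1|$, and the expectation of this over $Y$ is at most $4\eta^2$. Reject $Y$ if that proportion exceeds $\eta$, or if $\beta(Y) < \eta2^{-d}$. The rejected cosets contain a proportion at most $5\eta$ of $D$. For every other $Y$, let $D'$ be the part of $D \cap Y$ lying in typical cosets. The partners of $C'$ then cover all but a proportion $6\eta$ of $D$, and (2) follows.

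It remains to check (1). Let $Z \subseteq Y$ be a typical coset. The density of $D'$ on $Z$ is at least $2^{-d_1}$, and is at most $\frac{1+\eta}{1-\eta}$ times its density on $Y$. On the coset $F(C')+Z$, the function $\mu_{C'}*\mu_{D'}$, formed over $V'$, is thus at most $\frac{1+\eta}{1-\eta}$ times the function $\mu_{C'}*\mu_{D' \cap Z}$, formed over $W$. By Lemma \ref{absorb} the latter has $L^p$ norm at most $1+8\eta$. On the remaining cosets of $W$ the convolution vanishes. Hence
\[ \|\mu_{C'}*\mu_{D'}\|_p \leq \frac{(1+\eta)(1+8\eta)}{1-\eta} \leq 1+\delta. \qedhere \]
\end{proof}

We turn to the simulation. Set
\[ \delta := \frac{\eps}{100c}, \qquad K := \frac{100}{\delta}, \qquad d := \lceil (2c+2)\log_2K\rceil, \]
and take $r$ from Proposition \ref{refresh}. Divide the players into the teams $\{1,2\}$ and $\{3,4\}$. Recall that the set of inputs leading to any given node of the protocol is a product of four sets. Fix $z \in G$.

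\begin{definition}[States]
A \emph{state} $s$ consists of the following data:
\begin{itemize}
\item a node of $\Pi$, and a subspace $V$;
\item non-empty sets $A_1,\dots,A_4$, lying in four cosets of $V$ whose sum contains $z$, such that every input in the \emph{box} $A_1 \times \dots \times A_4$ leads to that node;
\item a choice of one team as \emph{resting} and the other as \emph{active}, such that the two resting sets form a flat pair over $V$;
\item a subspace $V_0 \leq V$ of codimension at most $r$, and a coset of $V_0$ containing a specified one of the resting sets.
\end{itemize}
The \emph{frame} of $s$ is the product of this coset of $V_0$ and the cosets of $V$ containing the other three sets. The state is \emph{dense} if both active sets have density at least $2^{-d}$ over $V$. Its \emph{weight} is
\[ m(s) := \frac{|A_1||A_2||A_3||A_4|}{|V||G|^3}. \]
\end{definition}

We arrange states in a tree, and at the same time describe a random walk down this tree, which is our algorithm. The initial state has the root of $\Pi$ as its node, $V=V_0=G$, all $A_i=G$, and $\{1,2\}$ resting. It has weight $1$.

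If the current state is not dense, the walk fails. If it is dense and its node is a leaf of $\Pi$, the walk \emph{succeeds} and outputs the corresponding transcript. Otherwise, write $A,B$ for the resting sets, with $A$ in the specified coset of $V_0$, and write $C,D$ for the active sets. We make one of two moves.

\emph{A message.} Suppose that the next speaker is active. The next bit splits the speaker's set into at most two non-empty parts. Each part gives a child, in which the node is advanced and all other data are unchanged. The walk chooses a part with probability proportional to its size. No query is made.

\emph{An exchange.} Suppose that the next speaker is resting. Apply Proposition \ref{refresh} to $C,D,V_0$, with choices that depend only on these data, and query $z$ so as to learn $z+V'$. For each rectangle $C' \times D'$, the number
\[ N := \mu_A*\mu_B*\mu_{V'}(z+x+y) \]
is the same for all $(x,y) \in C' \times D'$, and is determined by $z+V'$. Call the rectangle \emph{admissible} if $0<N \leq 1+2\delta$.

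There is a child for each admissible $C' \times D'$ and each pair of non-empty sets
\[ A' = A \cap (a+V'), \qquad B' = B \cap (b+V') \]
with $a+b+C'+D' \subseteq z+V'$. It has the same node, the subspace $V'$, and the sets $A',B',C',D'$. The pair $(C',D')$ is now resting, with specified coset $F(C')$. The walk picks $(x,y) \in C \times D$ uniformly, and fails unless this point lies in an admissible rectangle. It then chooses $(A',B')$ with probability proportional to $|A'||B'|$.

Every exchange is followed by a message unless the walk fails, so there are at most $2c$ moves. The walk is therefore a randomised parity decision tree of depth $c(d/\delta)^{O(1)} = (c/\eps)^{O(1)}$. When it fails, we let it output an arbitrary transcript.

Let $Q(s)$ be the probability that the walk visits $s$. Let $X$ be a uniformly random element of $G^4$ whose coordinates sum to $z$, and let $P(s)$ be the probability that $X$ lies in the box of $s$. The children of a state have disjoint boxes, contained in the box of their parent, so $X$ also determines a path down the tree. We compare the two paths by means of two lemmas.

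\begin{lemma}[Weights]\label{weights}
If $s$ has depth $t$ then $m(s) \leq (1+2\delta)^tQ(s)$.
\end{lemma}

\begin{proof}
In a message move from $s$, the child $s'$ is chosen with probability $m(s')/m(s)$. In an exchange, for a fixed admissible rectangle, the sum of $|A'||B'|$ over the permitted pairs is $N|A||B||V'|/|V|$. The child $s'$ is therefore chosen with probability
\[ \frac{|C'||D'|}{|C||D|}\cdot\frac{|A'||B'||V|}{N|A||B||V'|} = \frac{m(s')}{N\,m(s)} \geq \frac{m(s')}{(1+2\delta)m(s)}. \]
The claim follows by induction on $t$.
\end{proof}

\begin{lemma}[Most states are dense]\label{dense}
The sum of $P(s)$ over all states that are not dense is at most $\delta$.
\end{lemma}

\begin{proof}
Let $v(s)$ be the probability that $X$ lies in the frame of $s$. Conditional on this event, each active coordinate of $X$ is uniform on its coset of $V$. This is because the other active coordinate also ranges over a full coset of $V$. Thus $P(s) \leq 2^{-d}v(s)$ if $s$ is not dense.

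We claim that the sum of $v(s')$ over the children $s'$ of $s$ is at most $Kv(s)$. For a message this is clear, since there are at most two children and the frame does not change.

For an exchange, the frames of the children lie inside the frame of $s$, because $V' \leq V_0$. A point lies in at most one child's frame for each piece $C'$, and it can do so only if its coordinate corresponding to $C$ belongs to $F(C')$. That coordinate is conditionally uniform on a coset of $V$. By Proposition \ref{refresh}(3), the conditional expectation of the number of children's frames containing $X$ is at most $K$. This proves the claim.

It follows that the sum in the lemma is at most $2^{-d}\sum_{t=0}^{2c}K^t \leq \delta$.
\end{proof}

\emph{Proof of Theorem \ref{main1}.}
The path of $X$ can fail to end at a successful state in two ways. It may reach a state that is not dense, which by Lemma \ref{dense} has probability at most $\delta$. Alternatively, at an exchange from some dense state $s$, the point $X$ may lie in none of the children.

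In the second case, the active coordinates of $X$ lie either outside all the rectangles $C' \times D'$, or in a rectangle with $N>1+2\delta$. (A rectangle with $N=0$ gives no solutions.) By Propositions \ref{refresh}(2) and \ref{count}(2), such pairs form a proportion at most $2\delta$ of $C \times D$. Since $X$ is uniform on a set of size $|G|^3$, Proposition \ref{count}(1) shows that the probability of this happening at $s$ is at most
\[ \big(2\delta(1+2\delta)+\delta\big)m(s) \leq 4\delta\, m(s). \]
By Lemma \ref{weights}, the states of any one depth have total weight at most $(1+2\delta)^{2c} \leq 2$. Summing over the at most $2c$ moves, we find that
\[ \sum_{s \text{ successful}}P(s) \geq 1-\delta-16c\delta \geq 1-17c\delta. \]

For a successful state $s$, Proposition \ref{count}(1) with $E = C \times D$, together with Lemma \ref{weights}, gives
\[ P(s) \leq (1+3\delta)m(s) \leq (1+3\delta)(1+2\delta)^{2c}Q(s) \leq (1+10c\delta)Q(s). \]
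Therefore
\[ \sum_{s \text{ successful}}\min(P(s),Q(s)) \geq \frac{1-17c\delta}{1+10c\delta} \geq 1-\eps. \]
If $X$ lies in the box of a successful state, then its transcript is the one that the walk outputs at that state. So the two distributions of transcripts are within total variation distance $\eps$. The rules of the walk depend on $z$ only through the answers to its queries, and $z$ was arbitrary. \qed

\section{Proof of Theorem \ref{main2}}\label{sketch-sec}

Let $q$ be a large power of two, and let $\mathcal{S}$ be the family of all subsets of $\{1,\dots,16q\}$ of size $2q-1$. Write $e_J$, for $J \in \mathcal{S}$, for the standard basis of $\F_2^{\mathcal{S}}$. For $I \in \mathcal{S}$ put
\[ K_I := \operatorname{span}\{e_J : |I \cap J| \equiv q-1 \pmod 3\}. \]
Since $3$ does not divide $q$, we have $e_I \notin K_I$.

Let $n := 16q+|\mathcal{S}|$. Define $f : \F_2^{16q} \times \F_2^{\mathcal{S}} \to \{0,1\}$ by setting $f(w,u)=1$ exactly when $w$ is the indicator vector of some $I \in \mathcal{S}$ and $u \in K_I$. If $h$ denotes the binary entropy function, then
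\begin{equation}\label{sizes}
|\mathcal{S}| = 2^{(16h(1/8)+o(1))q}, \qquad \binom{16q}{q-1} = 2^{(16h(1/16)+o(1))q},
\end{equation}
where $16h(1/8) = 8.69\dots$ and $16h(1/16) = 5.39\dots$.

The protocol works in characteristic three. Random signs rule out systematic cancellation, and this is what allows $f$ to be total.

\begin{lemma}[The protocol]\label{upper}
We have $R^\to(f) \ll q$.
\end{lemma}

\begin{proof}
Suppose that the players hold $(w^1,u^1)$ and $(w^2,u^2)$, with sum $(w,u)$. They use public randomness to choose independent uniform signs $\sigma_J = \pm1$ for $J \in \mathcal{S}$. Player $i$ computes
\[ a^i := \sum_{J \in \mathcal{S}}\sigma_J(-1)^{u^i_J}(1_J,1) \in \F_3^{16q+1}. \]
The first player sends $w^1$ and $a^1$.

The second player now knows $w$, and answers $0$ unless $w=1_I$ for some $I \in \mathcal{S}$. In that case the second player computes, in $\F_3$,
\[ (a^1-a^2)\cdot(1_I,1-q) = 2\sum_{J : u_J=1}\sigma_J(-1)^{u^1_J}\big(|I \cap J|-q+1\big). \]
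If $u \in K_I$ then every term vanishes. If not, then some $\sigma_J$ has a non-zero coefficient, and the sum vanishes with probability at most $1/2$. Running the test twice, and answering $1$ only if both sums vanish, gives error at most $1/4$.
\end{proof}

\begin{lemma}[The lower bound]\label{lower}
We have $R^{\mathrm{lin}}(f) \geq \frac13|\mathcal{S}|\big/\binom{16q}{q-1}$.
\end{lemma}

\begin{proof}
Choose $I \in \mathcal{S}$, $b \in \F_2$ and then $v \in K_I$ uniformly at random. Consider the input $(1_I,v+be_I)$, on which $f$ takes the value $1-b$. By averaging, there is a deterministic sketch $(w,u) \mapsto L_1w+L_2u$, of dimension $k := R^{\mathrm{lin}}(f)$, which errs with probability at most $1/3$ on this distribution.

If $L_2e_I \in L_2K_I$ then, given $I$, the sketch is independent of $b$, and so it errs with probability $1/2$. Hence the family $\mathcal{S}'$ of those $I$ with $L_2e_I \notin L_2K_I$ has size at least $|\mathcal{S}|/3$. For each $I \in \mathcal{S}'$, the row space of $L_2$ contains a vector $y_I$ which annihilates $K_I$ but not $e_I$. The matrix $M_1 := (y_I \cdot e_J)_{I,J \in \mathcal{S}'}$ has rank at most $k$. Its diagonal entries are $1$, and its $(I,J)$ entry is zero whenever $|I \cap J|=q-1$.

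Now consider the matrix over $\F_2$ given by
\[ M_2 := \left(\binom{|I \cap J|}{q-1}\right)_{I,J \in \mathcal{S}'}. \]
Its entries count the sets of size $q-1$ contained in both $I$ and $J$, so it has rank at most $\binom{16q}{q-1}$. By Lucas' theorem, an entry is non-zero exactly when $|I \cap J| \equiv -1 \pmod q$. This means that either $I=J$ or $|I \cap J|=q-1$.

The entrywise product of $M_1$ and $M_2$ is therefore the identity matrix. The rank of an entrywise product is at most the product of the ranks, so $|\mathcal{S}'| \leq k\binom{16q}{q-1}$.
\end{proof}

\emph{Proof of Theorem \ref{main2}.}
By \eqref{sizes} we have $q \ll \log n$, and the bound in Lemma \ref{lower} exceeds $n^{0.37}$ when $q$ is large. The theorem now follows from Lemmas \ref{upper} and \ref{lower}. \qed

\begin{remark}
An adaptive tree can read $w$ and then test whether $u \in K_I$ with two random parity queries. Thus $R^\oplus(f) \ll \log n$, and the example is consistent with a positive answer to Problem \ref{lift} for two players.
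\end{remark}

\end{document}
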